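# Infinite-order melting of heterogeneous DNA

Claude

*Autonomous unpublished manuscript*

## Abstract

In the Poland-Scheraga model of DNA, excluded volume raises the loop exponent $c$ above 2, and a homogeneous molecule then melts through a first-order transition. For a molecule with a random sequence, the best available theorem says only that the transition is at least of second order. We prove that it is of infinite order. This holds for every $c\ge 3/2$, and hence for all the excluded-volume values of $c$, and for any nonzero amount of bounded, independent disorder. At a reduced distance $t$ below the melting temperature, the free energy and the fraction of bound pairs lie between $\exp[-Ct^{-1}\ln(1/t)]$ and $\exp(-\kappa t^{-1/3})$. At the melting point, the sum of the partition functions over all lengths is finite and has a power-law tail with exponent exactly $1/c$. The unzipping transition remains first order, but its critical force vanishes with an essential singularity at the melting temperature.

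## I. Introduction

When a solution of DNA is heated, the fraction $\theta$ of bound base pairs falls to zero and the two strands separate. Since GC pairs bind more strongly than AT pairs, the melting curve depends on the sequence [1]. A theory of the transition must therefore account both for the entropy of the open regions and for the variation of the binding energy along the chain.

The first effect is described by the Poland-Scheraga (PS) model [2], in which a loop of $\ell$ open pairs has a weight proportional to $s^\ell/\ell^c$. With equal binding energies the transition is continuous for $1<c\le2$ and first order for $c>2$. Ideal loops in three dimensions have $c=3/2$, and self-avoiding loops have $c\simeq1.76$ [3]. Kafri, Mukamel and Peliti [4] included the repulsion between a loop and the rest of the molecule. They obtained $c\simeq2.115$ in three dimensions and $c=2+13/32$ in two, and concluded that melting is first order. Their calculation gives every pair the same energy.

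The order of the transition for a random sequence has remained open. Giacomin and Toninelli [5] proved that the free energy $F$ is at most $Ct^2$, where $t=(T_{\rm M}-T)/T_{\rm M}$ and $T_{\rm M}$ is the melting temperature. Later work sharpened the constant and weakened the assumptions, but did not improve the power [6,7]. Numerical studies at $c=2.15$ have been read as showing a first-order transition [8] and as showing a continuous one with a finite exponent [9].

Strong-disorder arguments predict an essential singularity instead. Tang and Chaté [10] and Derrida and Retaux [11] proposed $\ln(1/F)\sim t^{-1/2}$, while Monthus [12] proposed $\ln(1/F)\sim t^{-1}$. The exponent $1/2$ has been proved for a simplified recursion on a tree [13], but that result does not apply to the PS model.

In this work we prove that the PS model itself has an essential singularity. Let $c\ge3/2$, and let the binding energies be independent, identically distributed, bounded and not constant. We show that there are constants $\kappa,C>0$ such that, for small $t>0$,

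$$
\exp\left[-C\,t^{-1}\ln(1/t)\right]\ \le\ F,\ \theta\ \le\ \exp\left[-\kappa\,t^{-1/3}\right]. \tag{1}
$$

Thus the transition is of infinite order, in the sense that $F$ and $\theta$ vanish faster than every power of $t$. We also consider the sum $W$ of the partition functions of closed chains of all lengths, each measured relative to two free strands. At $T_{\rm M}$ its distribution over sequences satisfies

$$
\kappa\,y^{-1/c}\le \mathbb P(W\ge y)\le C\,y^{-1/c},\qquad y\ge1. \tag{2}
$$

The proof uses one earlier theorem on the model, namely that disorder shifts the critical point [14–16]. It also borrows several ideas. Lower bounds from rare favorable stretches go back to Refs. [5,17], and fractional moments of order near $1/c$ to Refs. [14,18].

The closest work in method concerns a different system, the directed polymer in a bulk random medium. There Junk and Lacoin [19] used stopping times to show that the total and the largest point-to-point partition functions have the same power-law tail. Lacoin [20] then combined a convex comparison with an expansion about the critical point to show that the free energy vanishes faster than any power. We follow the same general plan. The new steps are Eq. (11), which rests on the one-dimensional structure of the chain, the moment bound (16), and the counting argument of Section IID.

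Section IIA defines the model, and Section IIB studies favorable stretches of the sequence. The upper bound in (1) and the tail (2) are proved in Section IIC, and the lower bound in Section IID. Sections IIE and IIF treat the end segment and the scope of the results. Section III deals with unzipping, and Section IV is a summary. Auxiliary estimates are proved in the Appendices.

## II. Thermal denaturation of heterogeneous DNA

### A. The model and basic analysis

Pair $0$ is kept bound. A bound pair $i\ge1$ has weight $w_i=\exp(\epsilon_i/T)$. The $\epsilon_i$ are independent, with a common nonconstant law on an interval $[\epsilon_-,\epsilon_+]\subset(0,\infty)$. We write $w_\pm=\exp(\epsilon_\pm/T)$, and use $\mathbb P$ and $\mathbb E$ for probability and average over sequences.

A loop of $\ell$ open pairs has weight $As^\ell/\ell^c$. We divide out a factor $s$ for each pair. Two consecutive bound pairs at distance $n$ then contribute $K(n)$, where $K(1)=1/s$ and $K(n)=(A/s)(n-1)^{-c}$ for $n\ge2$. We need only that $K(n)>0$, that $n^cK(n)$ has a positive limit, and that $\sum_nK(n)<1$. The last condition makes the chain melt at a finite temperature.

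The partition function of a segment bound at $a$ and at $b$ is

$$
Z_{a,b}=\sum_{k\ge1}\ \sum_{a=i_0<\dots<i_k=b}\ \prod_{j=1}^kK(i_j-i_{j-1})\,w_{i_j},\qquad Z_{a,a}=1. \tag{3}
$$

It depends only on $w_{a+1},\dots,w_b$. We set $W_{a,b}=\sum_{m=a}^bZ_{a,m}$, and abbreviate $Z_n=Z_{0,n}$, $W_n=W_{0,n}$ and $W=W_\infty$. Throughout, $\kappa$ and $C$ are positive constants that may change from line to line.

Three elementary properties will be used repeatedly. First, for $a\le m\le b$,

$$
Z_{a,m}Z_{m,b}\le Z_{a,b}\le C\,W_{a,m}Z_{m,b}. \tag{4}
$$

The lower bound keeps the configurations in which $m$ is bound. For the upper bound with $m<b$, let $i\le m<j$ be consecutive bound pairs and use $K(j-i)\le CK(j-m)$.

Second, summing (4) over the endpoint and using the boundedness of the weights gives

$$
W_{a,b}\le C\,W_{a,m}W_{m,b},\qquad W_{a,b}\le C\,W_{a,b-1}. \tag{5}
$$

Third, the sequence may be read backwards. For fixed $b$, the family $(w_aZ_{a,b}/w_b)_{1\le a\le b}$ has the same law as $(Z_{b-a})_{1\le a\le b}$. We call this *reflection*.

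Now multiply each $w_i$ by $e^h$. By (4) and the superadditive ergodic theorem, $F(T,h)=\lim n^{-1}\ln Z_n$ exists for almost every sequence and is not random. It is nonnegative, since $Z_n\ge\kappa n^{-c}$, and therefore it also equals $\lim n^{-1}\ln W_n$. It is continuous, nonincreasing in $T$ and convex in $h$.

The free energy in (1) is $F(T,0)$, and $T_{\rm M}$ is the lowest temperature at which it vanishes. Any limiting value $\theta$ of the mean bound fraction lies between the left and right $h$-derivatives of $F$ at $h=0$.

Cooling from $T_{\rm M}$ to $T$ multiplies each weight by a factor between $e^{h_-}$ and $e^{h_+}$, where $h_\pm=\epsilon_\pm t/T$. In particular $F(T,-h_+)=0$. Monotonicity and convexity give

$$
F(T_{\rm M},h_-)\le F(T,0)\le F(T_{\rm M},h_+),\qquad
\frac{F(T,0)}{h_+}\le\theta\le\frac{F(T_{\rm M},2h_+)}{h_+}. \tag{6}
$$

It therefore suffices to prove (1) for $F(h)\equiv F(T_{\rm M},h)$, with $h$ in place of $t$. Note that $F(0)=0$, while $F(h)>0$ for every $h>0$. From now on $T=T_{\rm M}$, and $h=0$ unless it is displayed.

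We finally state the theorem taken from the literature. If $c\ge3/2$ and $\ln w_i$ is nonconstant with finite exponential moments, the quenched critical field is strictly larger than the annealed one [14–16]. For $c>2$ this is due to Derrida, Giacomin, Lacoin and Toninelli [14], and the full range is covered in Ref. [16]. In our notation it reads

$$
\mathbb E[w_1]\sum_{n\ge1}K(n)>1\qquad\text{at }T=T_{\rm M}. \tag{7}
$$

The average $\mathbb EZ_n$ is the partition function of a homogeneous chain, and by (7) it grows exponentially. The rest of the proof requires only (7) and $c>1$.

### B. Favorable stretches at the melting point

For the lower bound in (1) we shall need the damped kernel $K(n)e^{-\lambda n}$, with $\lambda\ge0$. Its partition functions are $Z^\lambda_n=e^{-\lambda n}Z_n$. Reflection, (4) and (5) hold for it with constants independent of $\lambda$. Define

$$
q_\lambda=\sup\left\{q\ge0:\ \mathbb E[(Z_n^\lambda)^q]\le1\text{ for all }n\right\}. \tag{8}
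$$

The admissible $q$ form a closed interval, by Jensen's inequality and continuity. Equation (7) thus gives $q_0<1$.

This exponent governs the probability of a large partition function. In Appendix A we show that, when $q_\lambda$ is finite and $y\ge1$,

$$
G_\lambda(y)\equiv\mathbb P(Z^\lambda_n\ge y\text{ for some }n)\le y^{-q_\lambda}. \tag{9}
$$

We also show that for each $r>q_\lambda$ there is a $\lambda'>\lambda$ such that $q_{\lambda'}\le r$ and

$$
\mathbb P\left(Z_n^{\lambda'}\ge y\text{ for some }n\le C(1+\ln y)\right)\ge\kappa\,y^{-r},\qquad y\ge1. \tag{10}
$$

The constants in (10) depend on $r$ and $\lambda$. The bound remains true, with the same constants, for any damping smaller than $\lambda'$.

#### Step (i): A large sum contains a large term

Fix $r$ and $p$ with $q_0<r<p\le1$. Let $\lambda_p>0$ be the value of $\lambda'$ that (10) provides for $\lambda=0$. For $0\le\lambda\le\lambda_p$ we then have $q_\lambda<p$. Put

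$$
U=\Big[\sum_{n\ge0}(Z_n^\lambda)^p\Big]^{1/p}.
$$

We claim that, uniformly in these $\lambda$,

$$
\mathbb P(U\ge y)\le C\,G_\lambda(y),\qquad y\ge1. \tag{11}
$$

Let $\tau\le\infty$ be the first $n$ with $Z_n^\lambda\ge y$. For $j\ge1$, let $V_j$ be the number of $n<\tau$ with $ye^{-j}\le Z^\lambda_n<ye^{1-j}$. Whether $n$ is counted in $V_j$ is decided by $w_1,\dots,w_n$.

Independently of these weights, (10) gives probability at least $\kappa e^{-rj}$ that $Z^\lambda_{n,n+m}\ge e^j$ for some $m\le Cj$. If both events occur, (4) forces $n<\tau\le n+Cj$. For a given sequence at most $Cj$ values of $n$ satisfy this, and none does if $\tau=\infty$. Summing over $n$ gives

$$
\kappa e^{-rj}\,\mathbb EV_j\le Cj\,G_\lambda(y).
$$

Since $p>r$, it follows that

$$
\mathbb E\sum_{n<\tau}(Z^\lambda_n/y)^p\le\sum_{j\ge1}e^{p(1-j)}\,\mathbb EV_j\le C\,G_\lambda(y).
$$

If $U\ge y$, then either $\tau<\infty$ or the sum on the left is at least 1. Markov's inequality proves (11).

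#### Step (ii): The tail is a pure power

Let $W^\lambda=\sum_nZ_n^\lambda$ and $H(y)=\mathbb P(W^\lambda>y)$. For $y\ge1$, stop at the first $m$ with $W_m^\lambda>y$. By (5), $W^\lambda\le C_1y\,W^\lambda_{m,\infty}$ with a constant $C_1\ge1$. Given that $m$ is finite, the last factor is an independent copy of $W^\lambda$. Hence $H(C_1yy')\le H(y)H(y')$ for $y,y'\ge1$, and

$$
H(y)^k\ge H\big((C_1y)^k\big).
$$

Bound the right side from below by (10), with any exponent larger than $q_\lambda$. Take $k$-th roots, let $k\to\infty$, and then let the exponent decrease to $q_\lambda$. This gives $H(y)\ge(C_1y)^{-q_\lambda}$.

Since $p\le1$, we have $Z_n^\lambda\le W^\lambda\le U$. Together with (9) and (11) this yields, uniformly in $0\le\lambda\le\lambda_p$ and $y\ge1$,

$$
\kappa y^{-q_\lambda}\le G_\lambda(y)\le\mathbb P(W^\lambda\ge y)\le\mathbb P(U\ge y)\le Cy^{-q_\lambda}. \tag{12}
$$

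#### Step (iii): Joining favorable stretches

Take $\lambda=0$ and $y\ge4$. Set $n_{-1}=n_0=0$. Let $n_j$ be the first $n>n_{j-1}$ such that $W_{a,n}>y$ for some $a\in(n_{j-1},n]$, and let $a_j$ be such an $a$. The increments $n_j-n_{j-1}$, $j\ge1$, are independent and identically distributed. Denote their mean by $\mu(y)$. Applying (10) in disjoint windows shows that $\mu(y)\le C_r\,y^r\ln y$ for every $r>q_0$.

Keep these points fixed and turn on a field $h\ge0$. Choose $h_0>0$ with $e^{-h_0}w_+\sum_nK(n)\le1/2$, so that every $W_{a,b}(-h_0)$ is at most 2. Since $\ln W_{a,b}(h)$ is convex in $h$,

$$
\ln W_{a_j,n_j}(h)\ge\ln y+\frac h{h_0}(\ln y-\ln2)\ge(1+\kappa h)\ln y.
$$

In $W_{n_k}(h)$ keep only the configurations that bind $a_1,\dots,a_k$ and bind no pair $i\ge1$ outside the intervals $[a_j,n_j]$. The step arriving at $a_j$ has length at most $n_j-n_{j-2}$. Thus

$$
W_{n_k}(h)\ge\prod_{j=1}^k\kappa\,(n_j-n_{j-2})^{-c}\,W_{a_j,n_j}(h).
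$$

These length bounds add up to at most $2n_k$, and $n_k/k\to\mu(y)$ almost surely. Concavity of the logarithm therefore gives

$$
\mu(y)F(h)\ge(1+\kappa h)\ln y-c\ln\mu(y)-C. \tag{13}
$$

At $h=0$ the left side vanishes. Letting $y\to\infty$ shows that $cr\ge1$ for every $r>q_0$, that is,

$$
q_0\ge1/c. \tag{14}
$$

### C. Fractional moments and the upper bound

We now estimate

$$
S_L(q)=\sum_{n=0}^L\mathbb E[Z_n^q]
$$

and show that it controls the response to a small field. We use freely that $(\sum_ix_i)^q\le\sum_ix_i^q$ for $x_i\ge0$ and $0<q\le1$.

#### Step (i): Cutting the chain

Fix $p\in(q_0,1]$, and let $0\le\lambda\le\lambda_p$ and $0<q<q_\lambda$. In this step we omit the superscript $\lambda$, and the constants depend on neither $\lambda$ nor $q$.

Let $L$ be a power of 2 and let $1\le k\le n\le L$. Every configuration in $Z_n$ has unique consecutive bound pairs $a<k\le b$, so

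$$
Z_n\le\sum_{0\le a<k\le b\le n}Z_a\,K(b-a)\,w_bZ_{b,n}.
$$

Let $\ell$ be the smallest power of 2 that is at least $\max(k-a,\,b-k+1)$. Then $\ell\le L$ and $b-a\ge\ell/2$. Hence, with $\ell$ running over $1,2,4,\dots,L$,

$$
Z_n\le C\sum_\ell\ell^{-c}\,Y_\ell(k)\sum_{b=k}^{\min(k+\ell-1,\,n)}w_bZ_{b,n},
\qquad Y_\ell(k)\equiv\sum_{a=\max(0,\,k-\ell)}^{k-1}Z_a.
$$

The factor $Y_\ell(k)$ depends on the weights before $k$, and the sum over $b$ on the weights from $k$ on. By reflection, that sum divided by $w_n$ has the law of $Y_\ell(n+1-k)$. Consequently

$$
\mathbb E[Z_n^q]\le C\sum_\ell\ell^{-cq}\,\mathbb E[Y_\ell(k)^q]\,\mathbb E[Y_\ell(n+1-k)^q].
$$

This holds for each of the $n$ positions of the cut. Summing over $k$ and then over $n$, we find

$$
\sum_{n=1}^Ln\,\mathbb E[Z_n^q]\le C\sum_\ell\ell^{-cq}\Big(\mathbb E\sum_{k=1}^LY_\ell(k)^q\Big)^2. \tag{15}
$$

Each $Z_a$ occurs in at most $\ell$ of the sums $Y_\ell(k)$. Since $p\le1$, this implies $\sum_kY_\ell(k)^p\le\ell\,U^p$. Hölder's inequality then gives

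$$
\sum_{k=1}^LY_\ell(k)^q\le L\,(\ell/L)^{q/p}\,U^q.
$$

Integrating the tail (12) gives $\mathbb E[U^q]\le C/(q_\lambda-q)$. Inserting these bounds in (15), we obtain

$$
\sum_{L/2<n\le L}\mathbb E[(Z_n^\lambda)^q]\le\frac{C\,L^{1-cq}}{(q_\lambda-q)^2}\sum_\ell\Big(\frac\ell L\Big)^{q(2/p-c)}. \tag{16}
$$

#### Step (ii): Response to a small field

Return to $\lambda=0$. Let $0<q\le1$, and suppose that $\rho=h/\ln2$ satisfies $0<\rho\,S_L(q)\le1/2$. Let $\eta_i$ be new independent variables, equal to 1 with probability $\rho$ and to 0 otherwise. Denote by $\tilde Z_n$ the partition function with weights $2^{\eta_i}w_i$.

The function $Z_n^q$ is convex in the variables $\ln w_i$, being the exponential of a convex function. The mean of $\eta_i\ln2$ is $h$. By Jensen's inequality, $Z_n(h)^q$ is at most the average of $\tilde Z_n^{\,q}$ over $\eta$.

Write $2^{\eta_i}=1+\eta_i$ at every bound pair except the last, and expand:

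$$
\tilde Z_n\le2\sum_{k\ge1}\ \sum_{0=i_0<\dots<i_k=n}\eta_{i_1}\cdots\eta_{i_{k-1}}\prod_{j=1}^kZ_{i_{j-1},i_j}.
$$

The factors in each term are independent, and $\eta_i^q=\eta_i$. Therefore

$$
\mathbb E[W_L(h)^q]\le1+2\sum_{k\ge1}\rho^{k-1}S_L(q)^k\le5S_L(q).
$$

Iterating (5) over blocks of length $L$ gives $F(h)\le L^{-1}\mathbb E\ln[CW_L(h)]$. A second use of Jensen's inequality yields

$$
F(h)\le\frac{C+q^{-1}\ln[5S_L(q)]}{L}\qquad\text{whenever}\qquad h\,S_L(q)\le\frac{\ln2}2. \tag{17}
$$

If $S_\infty(q)$ were finite, we could let $L\to\infty$ and obtain $F(h)=0$ for some $h>0$. This is false, so

$$
S_\infty(q)=\infty\qquad\text{for all }0<q\le1. \tag{18}
$$

#### Step (iii): The tail exponent and the free energy

Suppose that $q_0>1/c$. Since $q_0<1$, we can choose $1/c<q<q_0<p\le1$ with $p<2q$. The quantity $L^{1-cq}(\ell/L)^{q(2/p-c)}$ is monotone in $\ell$, so it is at most $\max(L^{1-cq},L^{1-2q/p})$. Both powers are negative, and (16) has $1+\log_2L$ terms. Summing (16) over $L=1,2,4,\dots$ gives $S_\infty(q)<\infty$, contradicting (18). In view of (14),

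$$
q_0=1/c. \tag{19}
$$

Together with (12), this proves (2).

We now fix $p$ with $1/c<p<\min(1,2/c)$. For $1/(2c)\le q<q_\lambda$, the sum over $\ell$ in (16) is a uniformly bounded geometric series. Thus

$$
\sum_{L/2<n\le L}\mathbb E[(Z_n^\lambda)^q]\le\frac{C\,L^{1-cq}}{(q_\lambda-q)^2}. \tag{20}
$$

Take $\lambda=0$, any large integer $L$, and $q=1/c-1/\ln L$. Each of the $O(\ln L)$ dyadic ranges of $n$ that meet $[1,L]$ contributes at most $C(\ln L)^2$. Hence

$$
S_L\Big(\frac1c-\frac1{\ln L}\Big)\le C(\ln L)^3. \tag{21}
$$

The condition in (17) is therefore met by $L=\lfloor\exp(\kappa h^{-1/3})\rfloor$, for a small enough $\kappa$ and all small $h$. It gives $F(h)\le CL^{-1}\ln(1/h)$. After reducing $\kappa$,

$$
F(h)\le\exp(-\kappa h^{-1/3}). \tag{22}
$$

By (6), this is the upper bound in (1).

### D. The lower bound

To use (13) we need an upper bound on the spacing $\mu(y)$ of favorable stretches. Equation (2) is not sufficient, because one stretch may make the partition function large for many choices of endpoint. We control this multiplicity with (21).

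Let $x$ be large, $y=e^x$ and $L=\lceil e^{2x^2}\rceil$. In Appendix B we show that

$$
\mathbb P\left(Z_n\ge(w_+/w_-)\,y\text{ for some }n\le L\right)\ge\kappa\,y^{-1/c}. \tag{23}
$$

Call a site $b$ *high* if $Z_{a,b}\ge y$ for some $a$ with $\max(1,b-L)\le a<b$. By (23) and reflection, each $b>L$ is high with probability at least $\kappa y^{-1/c}$.

Let $b$ be high, and choose $j$ such that the corresponding $a$ lies in $(n_{j-1},n_j]$. Since $W_{a,b}>y$, the definition of $n_j$ gives $n_j\le b$. The same definition and (5) give $W_{a,n_j}\le Cy$. By (4),

$$
y\le Z_{a,b}\le Cy\,Z_{n_j,b}.
$$

Thus every high site satisfies $0\le b-n_j\le L$ and $Z_{n_j,b}\ge1/C$ for some $j\ge1$.

The sequence after $n_j$ is independent of the sequence up to $n_j$. By Markov's inequality and (21), the conditional mean number of such sites $b$ for a given $j$ is at most $C(\ln L)^3\le Cx^6$. Counting the high sites up to $N$ in these two ways gives

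$$
\kappa\,y^{-1/c}(N-L)\le Cx^6\,\mathbb E\,\#\{j\ge1:n_j\le N\}.
$$

Divide by $N$ and let $N\to\infty$. The elementary renewal theorem yields

$$
\mu(y)\le Cx^6e^{x/c}. \tag{24}
$$

When (24) is inserted in (13), the terms linear in $x$ that do not involve $h$ cancel:

$$
\mu(y)F(h)\ge\kappa hx-6c\ln x-C.
$$

Choose $x=C_2h^{-1}\ln(1/h)$ with $C_2$ large. For small $h$ the right side exceeds 1, and so

$$
F(h)\ge1/\mu(y)\ge\exp\left[-Ch^{-1}\ln(1/h)\right]. \tag{25}
$$

With (6), this completes the proof of (1).

### E. The end segment

Let the far end of a chain of $N$ pairs be free. After division by $s^\ell$, an open end of length $\ell\ge1$ has weight $\Lambda(\ell)=B\ell^{-\bar c}$, and $\Lambda(0)=1$. Following Ref. [4] we take $0\le\bar c<1$. The partition function is $\sum_{n\le N}Z_n\Lambda(N-n)$. It differs from $W_N$ by at most a power of $N$, so (1) holds for this boundary condition too.

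At $T_{\rm M}$, let $\Pi_N(m)$ be the thermal probability that some pair beyond $m$ is bound. Keeping only the term $n=0$ in its denominator gives

$$
\Pi_N(m)\le\sum_{m<n\le N}Z_n\,\frac{\Lambda(N-n)}{\Lambda(N)}.
$$

Since $\bar c<1$, we have $\sum_{N=n}^M\Lambda(N-n)/\Lambda(N)\le CM$. Therefore, for every $M$,

$$
\frac1M\sum_{N=1}^M\Pi_N(m)\le C\sum_{n>m}Z_n. \tag{26}
$$

By (2), the right side tends to zero as $m\to\infty$ for almost every sequence. On average over chain lengths, the end segment at $T_{\rm M}$ thus contains all but $O(1)$ pairs. In a homogeneous chain with $c>2$, by contrast, $Z_n$ tends to a positive constant at $T_{\rm M}$, and the last bound pair lies at a distance of order $N$.

### F. Summary and overview of thermal denaturation

The origin of the singularity is visible in (20). At the melting point the relevant moment has order $q=1/c$. Raised to this power, the loop weight becomes $1/\ell$, whatever the value of $c$. The sum that controls the response to a field then grows only as a power of $\ln L$. A small field therefore has an effect only on lengths that are exponentially large in a power of $1/h$.

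Disorder enters through the inequality $q_0<1$. A homogeneous chain has $Z_n\le1$ at its melting point, so $q_0=\infty$ and the argument does not apply. For $c<3/2$ and weak disorder, (7) fails and the homogeneous exponent is known to survive [21]. The range $c\ge3/2$ is thus the largest in which (1) can hold for arbitrarily weak disorder.

The first-order transition of Ref. [4] is recovered when the disorder is removed. Indeed, $F(T,h)$ lies between the free energies of the homogeneous chains with energies $\epsilon_-$ and $\epsilon_+$. When these tend to a common value, convexity makes $\theta$ converge to the homogeneous curve away from its transition point. Equation (1) describes the foot of the melting curve of an infinite chain, and is compatible with steep steps in finite molecules.

Two limitations should be stated. First, excluded volume enters only through $c$, as in Ref. [4], and we do not derive the PS weights from a self-avoiding chain. The conclusion is, however, the same for all the values of $c$ quoted in the Introduction. Second, we do not find the exact form of the singularity. If $\ln(1/F)=t^{-\psi+o(1)}$, our bounds give $1/3\le\psi\le1$. Both $\psi=1/2$ [10,11] and $\psi=1$ [12] remain allowed.

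## III. The unzipping transition

Suppose that a force $f$ pulls the strands apart at the free end. We adopt the end-segment weight obtained in Ref. [4] for self-avoiding strands. Up to a power of $\ell$, it is $s^\ell e^{g\ell}$ with $g=(f/f_0)^{1/\nu}$. Here $\nu$ is the size exponent of a self-avoiding walk and $f_0$ is proportional to $T$.

For almost every sequence $\ln Z_n=nF(T,h)+o(n)$. Hence

$$
\lim_{N\to\infty}\frac1N\ln\sum_{n=0}^NZ_n\,e^{g(N-n)}=\max\{F(T,h),\,g\}, \tag{27}
$$

and powers of $N-n$ do not change this limit.

Let $T<T_{\rm M}$. If $g<F(T,0)$, the right side equals $F(T,h)$ near $h=0$, and the bound fraction keeps its zero-force value. This value is positive by (6). If $g>F(T,0)$, the right side is independent of $h$ near zero, and the bound fraction vanishes. Unzipping is therefore first order, as found for random sequences in Ref. [22], and it takes place at $f_{\rm U}=f_0F(T,0)^\nu$.

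Equation (1) now bounds the phase boundary near the melting point:

$$
\exp\left[-Ct^{-1}\ln(1/t)\right]\le f_{\rm U}/f_0\le\exp\left[-\kappa t^{-1/3}\right]. \tag{28}
$$

This replaces the homogeneous law $f_{\rm U}\sim t^\nu$ of Ref. [4]. The jump of $\theta$ across the boundary obeys the same bounds, whereas for a homogeneous chain with $c>2$ it stays positive up to $T_{\rm M}$.

## IV. Summary

We have determined the order of the melting transition in the Poland-Scheraga model with a random sequence. For every $c\ge3/2$, including the excluded-volume values that make a homogeneous chain melt discontinuously, the free energy and the bound fraction have an essential singularity. At the melting point the summed partition function has tail exponent $1/c$. Unzipping remains first order, with a critical force that vanishes faster than any power of $T_{\rm M}-T$. The precise exponent of the singularity, which our bounds confine between $1/3$ and $1$, remains to be found.

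## Appendix A: Two tail estimates

To prove (9), let $\pi_L$ be the probability that $Z^\lambda_n\ge y$ for some $n\le L$. Restart the chain at the first such $n$, and repeat this $k$ times. By independence and (4), with probability at least $\pi_L^k$ we have $Z_n^\lambda\ge y^k$ for some $n\le kL$. Markov's inequality and (8) then give

$$
\pi_L^k\le(kL+1)\,y^{-kq_\lambda}.
$$

Taking $k$-th roots, and letting first $k$ and then $L$ tend to infinity, proves (9).

To prove (10), let $r>q_\lambda$. There is an $m$ with $\mathbb E[(Z_m^\lambda)^r]>1$. By continuity, $\phi\equiv\mathbb E[(Z_m^{\lambda'})^r]>1$ for some $\lambda'>\lambda$. In particular $q_{\lambda'}\le r$.

The variables $X_j=\ln Z^{\lambda'}_{(j-1)m,\,jm}$ are independent, identically distributed and bounded. Tilt the law of each by the density $e^{rX_j}/\phi$. The tilted mean is positive, because the convex function $u\mapsto\mathbb Ee^{uX_1}$ is larger at $u=r$ than at $u=0$.

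Let $R_k=X_1+\dots+X_k$, and let $\sigma$ be the first $k\ge0$ with $R_k\ge\ln y$. By Chebyshev's inequality, the event $\mathcal E=\{\sigma\le C(1+\ln y)\}$ has tilted probability at least $1/2$ if $C$ is large. On this event $R_\sigma\le\ln y+C$. Undoing the tilt,

$$
\mathbb P(\mathcal E)=\mathbb E_{\rm tilt}\left[\phi^\sigma e^{-rR_\sigma};\,\mathcal E\right]\ge\kappa\,y^{-r}.
$$

By (4), $Z^{\lambda'}_{m\sigma}\ge e^{R_\sigma}\ge y$ on $\mathcal E$, which proves (10).

## Appendix B: Length of a favorable stretch

We prove (23). Let $\lambda=e^{-x^2}$, with $x$ large enough that $\lambda\le\lambda_p$. We first show that, for large $x$,

$$
q_\lambda\le\frac1c+\frac2x. \tag{B1}
$$

Suppose otherwise, and put $q=1/c+1/x$. Summing (20) over powers of 2 gives

$$
S^\lambda\equiv\sum_{n\ge0}\mathbb E[(Z_n^\lambda)^q]\le1+Cx^2\sum_{j\ge0}2^{-cj/x}\le Cx^3.
$$

Write $K(n)=K(n)e^{-\lambda n}+D(n)$. For large $x$ we have $c/(2x)\le q$, and hence $(1-e^{-\lambda n})^q\le(\lambda n)^{c/(2x)}$. It follows that

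$$
\Delta\equiv w_+^q\sum_{n\ge1}D(n)^q\le C\lambda^{c/(2x)}\sum_{n\ge1}n^{-1-c/(2x)}\le Cx\,e^{-cx/2}.
$$

Expand (3) in the number $k$ of steps that carry the factor $D$. These steps separate $k+1$ damped partition functions, possibly of zero length, which depend on disjoint sets of weights. Bounding the weight at the end of each $D$-step by $w_+$, we obtain

$$
S_\infty(q)\le\sum_{k\ge0}(S^\lambda)^{k+1}\Delta^k.
$$

Since $S^\lambda\Delta\le Cx^4e^{-cx/2}$, the series converges for large $x$. This contradicts (18) and proves (B1).

Now put $y'=(w_+/w_-)e^x$. By (12) and (B1), $G_\lambda(y')\ge\kappa e^{-x/c}$. If $Z_n^\lambda\ge y'$ for some $n>L=\lceil\lambda^{-2}\rceil$, then $Z_n\ge e^{1/\lambda}$. By (9) and (19), this has probability at most $\exp(-e^{x^2}/c)$, which is negligible compared with $e^{-x/c}$. Hence, with probability at least $\kappa e^{-x/c}$, some $n\le L$ satisfies $Z_n\ge Z_n^\lambda\ge y'$. This is (23).
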